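\documentclass{elsarticle}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\begin{frontmatter}
\title{Characterizing Ellipsoids Using Zoll Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A Zoll metric has all geodesics closed and of one length. The classical Zoll metrics on the $n$-sphere stretch the round metric across concentric spheres according to an arbitrary profile function. This paper shows that every nested family of ellipsoids in a hemisphere can replace the concentric spheres. Conversely, when $n\geq 3$, a foliation by closed hypersurfaces in a hemisphere carries Zoll deformations with arbitrary profile only if its leaves are ellipsoids.
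\end{abstract}
\end{frontmatter}

\section{Introduction}

A \emph{Zoll metric} on $S^n$ is a Riemannian metric whose geodesics are all closed with prime length $2\pi$. Up to scale, these are all the metrics on $S^n$ with only closed geodesics \cite{GG,RW,Dit}. Adelstein and Schmidt \cite{AS} proved that a Zoll metric is round when every point lies on a \emph{half-geodesic}, a closed geodesic each half of which minimizes length. We study the complementary problem, which goes back to Zoll \cite{Zoll}: in what ways can a Zoll metric fail to be round?

Let $g_0$ be the round metric on the unit sphere $S^n\subset\R^{n+1}$ and let $\alpha$ be the antipodal map. A symmetric $2$-tensor is \emph{integrable} if it is the derivative at $g_0$ of a smooth curve of Zoll metrics. Every odd tensor, meaning $\alpha^*k=-k$, satisfies the linearized Zoll condition (cf. \cite{Tsu}). On $S^2$, Guillemin \cite{Gui} integrated $fg_0$ for every odd function $f$, and LeBrun and Mason \cite{LM} described the Zoll metrics near $g_0$ by holomorphic disks.

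In higher dimensions the problem is overdetermined, and Kiyohara \cite{K1} found an obstruction to integrability at second order. Examples nevertheless exist. Weinstein's rotationally symmetric metrics \cite[Chapter 4]{besse} contain an arbitrary function of one variable, and Kiyohara \cite{K2} found others among Liouville manifolds, whose geodesic equations separate in confocal coordinates. Our main result determines which foliations in a hemisphere carry such an arbitrary function.

Let $H=\{x_0>0\}\subset S^n$. Central projection identifies $H$ with the affine space $\{x_0=1\}$ and great circles with lines. An \emph{ellipsoid} in $H$ is a hypersurface that projects to an ellipsoid. A \emph{shell} is a smooth proper submersion $s\colon U\to I$ from an open subset of $H$ onto an open interval, with connected \emph{leaves} $L_r=s^{-1}(r)$. For a tensor $k$ with compact support in $H$, put $k^{\odd}=k-\alpha^*k$.

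\begin{thm}\label{main}
For a shell $s\colon U\to I$ in $S^n$ with $n\geq3$, the following are equivalent.
\begin{enumerate}
\item There is a smooth symmetric $2$-tensor $a$ on $U$, whose restriction to the leaves is nonzero on a dense subset of $U$, such that $(c(s)\,a)^{\odd}$ is integrable for every $c\in C_c^\infty(I)$.
\item Every leaf is an ellipsoid.
\end{enumerate}
\end{thm}

No convexity or symmetry is assumed in (1), and the integrating curves of metrics are unrestricted. One consequence is that the profile can never depend freely on a second variable, as it does in Guillemin's theorem.

\begin{cor}\label{two}
Let $n\geq3$, let $s$ be a shell, and let $a$ be a smooth symmetric $2$-tensor on $U$ whose restriction to the leaves is nowhere zero. If $\beta\in C^\infty(U)$ is nonconstant on some leaf, then $(F(s,\beta)\,a)^{\odd}$ fails to be integrable for some $F\in C_c^\infty(I\times\R)$.
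\end{cor}

The implication from (2) to (1) comes from an explicit construction that is not perturbative. Let $A_r$, $r\in I$, be a smooth family of symmetric matrices of signature $(n,1)$, each positive definite on $\{x_0=0\}$. Put
$$\Omega_r=\{x\in H:\langle A_rx,x\rangle<0\},\qquad L_r=\partial\Omega_r .$$
Call the family \emph{nested} if
$$m(x):=-\langle \partial_rA_r\,x,x\rangle>0\qquad\text{whenever } x\in L_r .$$
The convex sets $\Omega_r$ then increase with $r$, and the ellipsoids $L_r$ are the leaves of a shell $s$ with $\nabla s=2A_sx/m$. Let $\nu=\nabla s/|\nabla s|$. For $c\in C_c^\infty(I)$ define
\begin{equation}\label{gpm}
h=c(s)\,\frac{|A_sx|^2}{m},\qquad g_\pm=g_0+\big((1\pm h)^2-1\big)\,\nu^\flat\otimes\nu^\flat ,
\end{equation}
with $h=0$ and $g_\pm=g_0$ off $U$. When $|h|<1$, let $g_c$ be the smooth metric equal to $g_+$ on $H$ and to $\alpha^*g_-$ on $S^n\setminus H$.

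\begin{thm}\label{exist}
Let $n\geq2$. For every nested family and every $c\in C_c^\infty(I)$ with $|h|<1$, the metric $g_c$ is Zoll and all its geodesics are simple. If $S_2$ denotes the second elementary symmetric function of the principal curvatures of the leaves in $g_0$, then
\begin{equation}\label{scal}
\int_{S^n}\Scal_{g_c}\,dv_{g_c}-\int_{S^n}\Scal_{g_0}\,dv_{g_0}=4\int_U\frac{h^2}{1-h^2}\,S_2\,dv_{g_0}.
\end{equation}
In particular, $g_c$ is not round when $n\geq3$ and $c\neq0$.
\end{thm}

Ellipsoids form a manifold of dimension $n(n+3)/2$. A nested family up to reparametrization, together with $c$, therefore amounts to $n(n+3)/2$ free functions of one variable. The next Corollary contrasts with the results of \cite{AS}.

\begin{cor}\label{half}
Let $n\geq 2$ and let $\Omega$ be the inside of any ellipsoid in $H$. Arbitrarily $C^\infty$-close to $g_0$ there is a Zoll metric of diameter $\pi$ in which every point of $\Omega\cup-\Omega$ realizes the diameter, but no geodesic is a half-geodesic.
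\end{cor}

The construction rests on Joachimsthal's classical identity for chords of a quadric. Arnold and Tabachnikov \cite{AT} showed that this identity characterizes quadrics, and Berger \cite{Ber} showed that in higher dimensions only quadrics admit caustics. Theorem \ref{main} is in the same spirit, but its proof uses neither result. It combines a second order obstruction, treated for conformal deformations in \cite{K1}, with John's equations \cite{John,Sha} and the theorem of Maschke, Pick and Berwald \cite{NS}.

We do not classify all Zoll metrics, nor decide whether a single half-geodesic forces roundness when $n\geq3$.

\section{Orienting Examples}

The first two examples recover known types of Zoll metric. The last two illustrate what Theorems \ref{main} and \ref{exist} add.

\begin{ex}\normalfont
If the leaves are concentric spheres, then $h$ is constant on each leaf. In polar coordinates,
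$$g_c=(1+\eta(\cos\theta))^2d\theta^2+\sin^2\theta\;g_{S^{n-1}}$$
with $\eta$ odd. These are metrics of Zoll and Weinstein \cite[Chapter 4]{besse}.
\end{ex}

\begin{ex}\normalfont
If $A_r=(B+r)^{-1}$ with $B$ diagonal, then the leaves are confocal. Here $m=|A_sx|^2$ and $h=c(s)$, so $g_c$ is of the separable type studied in \cite{K2}. Every reflection $x_i\mapsto-x_i$ with $i\geq1$ is an isometry.
\end{ex}

\begin{ex}\normalfont
A nested family need not retain these symmetries. Let $n\geq3$. Begin with small spheres about a point $p$ having no zero coordinate, and end with confocal ellipsoids around them, where $B$ has distinct entries. Join the two parts by interpolating the matrices linearly and rounding the corners. Let $c\geq0$ be positive on exactly one interval in each part and zero elsewhere.

By the Gauss equation, the interior of the set where $g_c$ has constant curvature one is the complement of four closed layers. It has five components arranged in a chain. An isometry preserves the middle component, and agrees there with an orthogonal map preserving the outermost quadric. It does not exchange the two sides, since their volumes differ. The orthogonal map is therefore a change of signs of $x_1,\dots,x_n$. This map preserves $g_c$ across the confocal layers, so it agrees with the isometry up to the spherical layers. Hence it fixes $p$, and the isometry is the identity.
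\end{ex}

\begin{ex}\normalfont
Let $n\geq3$ and let $s$ be a shell whose leaves have definite second fundamental form but are not all ellipsoids. Then for each nowhere zero function $\varphi$, some tensor $(c(s)\,\varphi\,ds^2)^{\odd}$ is not integrable. This follows from Theorem \ref{main} and identity \eqref{gauge} below. When $n=2$ all these tensors are integrable, by \cite{Gui} and uniformization.
\end{ex}

\section{Proofs}

Unless indicated otherwise, $d$, $\nabla$ and $\langle\,,\rangle$ refer to $g_0$. The results are first deduced from two Propositions, whose proofs close the section.

Given the data of Theorem \ref{exist}, fix $r_0<r_1$ in $I$ with $\supp c\subset(r_0,r_1)$. Call a unit vector $u$ at a point $z$ \emph{innermost} in either of two cases:
\begin{enumerate}
\item[(i)] $u$ is tangent to a leaf $L_r$ with $r_0\leq r<r_1$; put $r_u=r$.
\item[(ii)] $z$ is the midpoint of a chord of $L_{r_0}$ and $u$ is tangent to the chord; put $r_u=r_0$.
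\end{enumerate}
Such a vector has unit length for $g_\pm$ as well. Let $\gamma_\pm^u$ be the $g_\pm$-geodesic with initial velocity $u$, stopped when it reaches $L_{r_1}$.

\begin{prop}\label{match}
Let $u$ be innermost. For $r_u<r\leq r_1$, the geodesic $\gamma^u_\pm$ meets $L_r$ exactly once, at a point $x_\pm^u$ and a time $t_\pm^u$. For each such $r$,
\begin{equation}\label{eq}
d(x_+^u,x_-^{-u})=t_+^u+t_-^{-u}\qquad\text{and}\qquad d(x_+^u,x_-^{u})<t_+^u+t_-^{u}.
\end{equation}
At $r=r_1$, the geodesics $\gamma_+^u$ and $\gamma_-^{-u}$ are tangent to the chord joining their endpoints and point away from each other. Finally, every $g_\pm$-geodesic that meets $\Omega_{r_1}$ has an innermost velocity vector.
\end{prop}

\begin{proof}[Proof of Theorem \ref{exist} assuming Proposition \ref{match}]
A geodesic of $g_c$ that misses $\Omega_{r_1}\cup-\Omega_{r_1}$ is a great circle. Replacing $c$ by $-c$ exchanges the two hemispheres, so it suffices to follow a geodesic with innermost initial velocity $u$ at $z\in H$. In the following list, all points and times are taken at $r=r_1$. The geodesic traverses, in order:
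\begin{enumerate}
\item the curve $\gamma_+^u$, from $z$ to $x_+^u$;
\item a great circle arc of length $\pi-d(x_+^u,x_-^{-u})$, from $x_+^u$ to $-x_-^{-u}$;
\item the curve $\alpha\gamma_-^{-u}$ backwards to $-z$, and then $\alpha\gamma_-^{u}$ to $-x_-^u$;
\item a great circle arc of length $\pi-d(x_+^{-u},x_-^{u})$, from $-x_-^u$ to $x_+^{-u}$;
\item the curve $\gamma_+^{-u}$ backwards, arriving at $z$ with velocity $u$.
\end{enumerate}
The arcs in (2) and (4) miss $\pm\Omega_{r_1}$ by convexity, and the velocities match at the junctions by Proposition \ref{match}. By \eqref{eq}, the geodesic reaches $-z$ at time $\pi$ and closes at time $2\pi$.

To see that it is simple, let $P^u$ be $\gamma_+^u$ followed by the arc in (2), and let $P^{-u}$ be $\gamma_+^{-u}$ followed by the reverse of the arc in (4). Each is embedded. Suppose they meet at $q\neq z$, after lengths $\ell^+$ and $\ell^-$ respectively. Take $r=s(q)$ if $q\in\overline\Omega_{r_1}$, and $r=r_1$ otherwise. Then $r>r_u$. By \eqref{eq} and the triangle inequality,
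$$t_-^{-u}+\ell^+=d(x_-^{-u},q)<t_-^{-u}+\ell^- .$$
Thus $\ell^+<\ell^-$. Exchanging $u$ and $-u$ gives $\ell^-<\ell^+$, a contradiction. With the signs of $g_\pm$ exchanged, the same argument shows that the two curves in (3) meet only at $-z$. Hence the geodesic is simple and has prime length $2\pi$.

For \eqref{scal}, write $g_0=N^2ds^2+g_s$ along the flow of $\nabla s/|\nabla s|^2$. Then $g_\pm=f^2N^2ds^2+g_s$ with $f=1\pm h$. The Gauss and Riccati equations, and one integration by parts in $s$, express the total scalar curvature of $s^{-1}[r_0,r_1]$ in this metric as
$$\int\Big(f\,\Scal_{L_s}+\frac{2S_2}{f}\Big)\,dv_{g_0}$$
plus a boundary term independent of $c$. Adding the contributions of $f=1+h$ and $f=1-h$ gives \eqref{scal}. When $n\geq3$, $S_2$ is positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{half}]
Choose a nested family with $\Omega_{r_0}=\Omega$, and a small nonzero $c\geq0$ supported in $(r_0,r_1)$. By the preceding proof, every geodesic from $p\in\pm\Omega$ is at $-p$ at time $\pi$. As geodesics are simple, the $g_c$-distance from $p$ to $-p$ is $\pi$. No distance exceeds $\pi$, since geodesics close at time $2\pi$.

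Suppose there is a half-geodesic. It meets the equator $\partial H$ at a point $p$, which realizes the diameter. By \cite[Proposition 3.1]{AS}, all geodesics from $p$ are at one common point at time $\pi$. Those in the equator show that this point is $-p$. Take a geodesic from $p$ that meets $\{h>0\}$. It crosses the equator exactly twice per period, so one of its halves joins $p$ to $-p$ inside $\overline H$ and meets $\{h>0\}$. On $\overline H$ we have $g_c\geq g_0$, with strict inequality along part of this half. Its length therefore exceeds $\pi$, a contradiction.
\end{proof}

Now let $s$ be an arbitrary shell and $a$ a symmetric $2$-tensor on $U$. For $x\in U$ and $v\in T_xS^n$ put
$$\gamma_v(t)=\exp_x(tv),\qquad s_v=s\circ\gamma_v,\qquad f_v=a(\dot\gamma_v,\dot\gamma_v).$$
The derivatives $\sigma_j(v)=s_v^{(j)}(0)$ and $f_j(v)=f_v^{(j)}(0)$ are homogeneous polynomials in $v$. Let $L$ be the leaf through $x$. Call $x$ \emph{elliptic} if $\sigma_2$ is definite on $T_xL$. At an elliptic point, call $v\in T_xL\setminus\{0\}$ \emph{good} if the line it spans in $H$ is tangent to $L$ only at $x$. Good vectors form an open cone in $T_xL$. Below, divisibility refers to real polynomials on $T_xL$.

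\begin{prop}\label{key}
Let $n\geq3$, and suppose that $(c(s)a)^{\odd}$ is integrable for all $c\in C_c^\infty(I)$. At an elliptic point having a good vector:
\begin{enumerate}
\item $\sigma_2$ divides $f_0$ or $\sigma_3$;
\item if $f_0=\varphi\sigma_2$ for a number $\varphi\neq0$, and $\sigma_2$ divides $f_1-\varphi\sigma_3$, then $\sigma_2$ divides $\sigma_3$.
\end{enumerate}
\end{prop}

We also use the theorem of Maschke, Pick and Berwald \cite[Chapter II, Theorem 4.5]{NS}, in the following form. Let $C\subset\R^n$, $n\geq3$, be a connected hypersurface with definite second fundamental form. At each point, write $C$ as a graph $q_2+q_3+\cdots$ over its tangent plane, with $q_j$ homogeneous of degree $j$. If $q_2$ always divides $q_3$, which means that the Fubini--Pick cubic form vanishes, then $C$ is an open subset of a nonsingular quadric.

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{exist} and Proposition \ref{key}]
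Assume (2). Each leaf determines its matrix $A_r$ up to scale. Locally in $r$, this matrix spans the kernel of a linear system $\langle Ax_i(r),x_i(r)\rangle=0$, for finitely many smoothly varying points $x_i(r)\in L_r$. It can therefore be chosen to depend smoothly on $r$. Differentiating $\langle A_sx,x\rangle=0$ gives $2A_sx=m\nabla s$, so $m$ never vanishes. After replacing $s$ by $-s$ if necessary, the family is nested. By Theorem \ref{exist}, the tensor
$$\frac{d}{d\tau}\Big|_{\tau=0}g_{\tau c}=\tfrac12\big(c(s)\,m\,ds^2\big)^{\odd}$$
is integrable for every $c$. For any function $\varphi$ and any $C\in C_c^\infty(I)$, the vector field $X=C(s)\varphi\nabla s$ satisfies
\begin{equation}\label{gauge}
\tfrac12\mathcal L_Xg_0=C'(s)\,\varphi\,ds^2+C(s)\,\Sym\nabla(\varphi\,ds).
\end{equation}
Adding a Lie derivative of $g_0$ preserves integrability, because pullbacks of Zoll metrics are Zoll. So (1) holds with $a=\Sym\nabla(m\,ds)$. Its restriction to the leaves is $m\nabla^2s$, which is positive definite.

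Assume (1). We first show that good vectors are dense at the elliptic points of each leaf $L$. Regard $L$ as a compact hypersurface of $\R^n$, and let $L'$ be its elliptic part. The set
$$Z=\{(x,y)\in L'\times L:\ 0\neq y-x\in T_xL\}$$
is a manifold of dimension $2n-3$, as the second fundamental form at $x$ is nonzero on $y-x$. Map $Z$ to the unit tangent bundle of $L'$, which has the same dimension, by $(x,y)\mapsto(x,(y-x)/|y-x|)$. If the line $xy$ is also tangent to $L$ at $y$, then $(0,y-x)$ is tangent to $Z$ and lies in the kernel of the differential. So, up to sign, a unit vector that is not good is a critical value. Sard's theorem gives the density.

Let $W\subset U$ be the open set of elliptic points where $\sigma_2$ does not divide $\sigma_3$. By Proposition \ref{key}(1) and continuity, $a=\varphi\nabla^2s$ on the tangent spaces of the leaves in $W$, for a smooth function $\varphi$. Differentiate this identity along a geodesic of a leaf with initial velocity $v$. The initial acceleration of that geodesic in $S^n$ is $-\sigma_2(v)\nabla s/|\nabla s|^2$. Hence
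$$f_1\equiv\varphi\,\sigma_3\pmod{\sigma_2}.$$
By Proposition \ref{key}(2) and continuity, $\varphi=0$ on $W$. The density hypothesis on $a$ now forces $W$ to be empty.

Near a point of a leaf, $s$ differs by a constant from a nonvanishing multiple of the defining function of the graph $q_2+q_3+\cdots$. Also, changing from the parameter $t$ to an affine parameter on tangent lines alters $\sigma_3$ by a multiple of $\sigma_2$. So $q_2$ divides $q_3$ at every elliptic point.

Each leaf $L$ is compact in $\R^n$ and therefore has an elliptic point. A component $C$ of its elliptic part is an open subset of a nonsingular quadric. The second fundamental form of this quadric is definite at one point, hence everywhere. At a limit point of $C$, the leaf and the quadric agree to second order, so that point is elliptic. Thus $C$ is closed, and $C=L$. A compact hypersurface contained in a nonsingular quadric is an ellipsoid.
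\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
Suppose all these tensors are integrable. By Theorem \ref{main}, a leaf $L_r$ on which $\beta$ is nonconstant is an ellipsoid. Choose $G\in C_c^\infty(I\times\R)$ such that $G(s,\beta)$ vanishes on a nonempty open subset of $L_r$, but not on all of $L_r$. For small $\epsilon\neq0$, the function $\tilde s=s+\epsilon G(s,\beta)$ is a shell on whose leaves $a$ is nowhere zero. Each function $c(\tilde s)$ has the form $F(s,\beta)$, so $\{\tilde s=r\}$ is an ellipsoid too. It shares an open set with $L_r$ and yet differs from $L_r$, which is impossible.
\end{proof}

The proof of Proposition \ref{match} uses chord length as a calibration for pairs of curves. For distinct $x,y\in L_r$ at distance $\ell$, let
$$u_{xy}=\frac{x\cos\ell-y}{\sin\ell}$$
be the unit vector at $x$ pointing away from $y$. Since $\langle A_rx,x\rangle=\langle A_ry,y\rangle=0$, we have Joachimsthal's identity
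\begin{equation}\label{joa}
\langle A_rx,u_{xy}\rangle=-\frac{\langle A_rx,y\rangle}{\sin\ell}=\langle A_ry,u_{yx}\rangle .
\end{equation}
By convexity, the vectors $u_{xy}$ are exactly the unit vectors at $x$ with positive $\nu$-component. Let $\Theta_\pm$ be the linear isometry from $g_0$ to $g_\pm$ that fixes vectors tangent to the leaves and sends $\nu$ to $\nu/(1\pm h)$.

\begin{lemma}\label{cal}
Let $x(r),y(r)\in L_r$ be $C^1$ curves. Wherever $x\neq y$,
$$\frac{d}{dr}\,d(x,y)\leq|x'|_{g_+}+|y'|_{g_-}.$$
Equality holds if and only if $x'$ and $y'$ are positive multiples of $\Theta_+u_{xy}$ and $\Theta_-u_{yx}$ respectively.
\end{lemma}

\begin{proof}
The normal component of $x'$ is $\nu/|\nabla s|$. So \eqref{gpm} and $\nabla s=2A_sx/m$ give
$$\Theta_+^{-1}x'=x'+\frac{h\,\nu}{|\nabla s|}=x'+\tfrac12c(r)A_rx .$$
Similarly, $\Theta_-^{-1}y'=y'-\tfrac12c(r)A_ry$. By \eqref{joa}, the two added terms cancel in
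$$\langle u_{xy},\Theta_+^{-1}x'\rangle+\langle u_{yx},\Theta_-^{-1}y'\rangle=\langle u_{xy},x'\rangle+\langle u_{yx},y'\rangle=\frac{d}{dr}\,d(x,y).$$
Now apply the Cauchy--Schwarz inequality to the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{match}]
The equality case of Lemma \ref{cal} is a smooth ordinary differential equation on
$$\{(x,y)\in U\times U: s(x)=s(y),\ x\neq y\}.$$
Call its solutions \emph{matched pairs}. Along a matched pair, $d(x,y)$ increases by the sum of the $g_+$-length of $x$ and the $g_-$-length of $y$. So a matched pair extends forward to $r_1$. It extends backward to $r_0$ unless $d(x,y)$ first tends to zero.

The two curves of a matched pair are, up to parametrization, geodesics of $g_+$ and $g_-$. Indeed, consider a $C^1$-small variation of a compact piece of $x$ with fixed endpoints. It remains transverse to the leaves and can be parametrized by $s$. Lemma \ref{cal}, with $y$ unchanged, shows that it is no shorter than $x$. The same argument applies to $y$.

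In case (ii), $\gamma_+^u$ and $\gamma_-^{-u}$ first run to opposite ends of the chord. By uniqueness of geodesics, they continue as a matched pair.

Consider case (i). The $g_\pm$-Hessian of $s$ satisfies
\begin{equation}\label{hess}
\operatorname{Hess}_{g_\pm}s\,(u,u)=(1\pm h)^{-2}\,\nabla^2s(u,u)>0 .
\end{equation}
So $s$ has positive derivative along $\gamma_+^u$ for small positive times. At one such time, write the velocity as $\Theta_+u_{xy}$, and follow the matched pair through $(x,y)$ backward. Its first curve is $\gamma_+^u$. The pair cannot extend to the level $r_u$, where $\gamma_+^u$ is tangent to the leaf. Hence $d(x,y)\to0$ as $r$ decreases to some $r_*\geq r_u$.

In this limit the chord becomes tangent to the leaf, and therefore so does $\gamma_+^u$. Thus $r_*=r_u$ and $x,y\to z$. Moreover $u_{xy}\to u$, so $u_{yx}\to-u$ and $\Theta_-u_{yx}\to-u$. The second curve is consequently $\gamma_-^{-u}$.

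In both cases, $\gamma_+^u$ and $\gamma_-^{-u}$ form a matched pair for $r>r_u$. This proves the unique crossing of each leaf and the equality in \eqref{eq}. As $h=0$ on $L_{r_1}$, it also proves the assertion at $r=r_1$.

For the strict inequality, apply Lemma \ref{cal} to $x_+^u$ and $x_-^u$. Their distance is locally Lipschitz in $r$, and its derivative vanishes almost everywhere on its zero set. So $t_+^u+t_-^u-d(x_+^u,x_-^u)$ is nondecreasing, and it suffices to show that it is positive for $r$ near $r_u$. In case (ii), the points coincide at $r_0$ while the times are positive. In case (i), \eqref{hess} shows that $t_+^u/t_-^u$ has a finite positive limit as $r\to r_u$. Then
$$d(x_+^u,x_-^u)\leq|t_+^u-t_-^u|+O\big((t_+^u)^2\big)<t_+^u+t_-^u .$$

Finally, take a $g_+$-geodesic meeting $\Omega_{r_1}$; the case of $g_-$ is symmetric. If it meets $\Omega_{r_0}$, it contains a chord of $L_{r_0}$. Otherwise it meets a leaf $L_r$ with $r_0\leq r<r_1$. If it is transverse there, then after reversing it if necessary, it is the first curve of a matched pair. Followed backward, the pair must degenerate at a level at least $r_0$. At that level the geodesic is tangent to the leaf.
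\end{proof}

Three Lemmas precede the proof of Proposition \ref{key}. For a symmetric $2$-tensor $k$ and a unit speed great circle $\gamma$, let
$$\mathcal Ik(\gamma)=\int_0^{2\pi}k(\dot\gamma,\dot\gamma)\,dt .$$
The first variation of this integral along a periodic field $Y$ is $\int\langle Z_k,Y\rangle\,dt$, where
$$\langle Z_k,w\rangle=(\nabla_wk)(\dot\gamma,\dot\gamma)-2(\nabla_{\dot\gamma}k)(\dot\gamma,w).$$
The normal component $Z_k^\perp$ takes values in a fixed subspace of $\R^{n+1}$, the orthogonal complement of the plane of $\gamma$. If $k$ is odd, then $Z_k^\perp$ is $\pi$-periodic. For odd $k$ and $l$, put
$$Y_k(t)=\int_0^\pi|\sin(t-t')|\,Z_k^\perp(t')\,dt',\qquad \mathcal B(k,l)(\gamma)=\int_0^\pi\langle Y_k,Z_l^\perp\rangle\,dt .$$
The field $Y_k$ is smooth in $t$ and $\gamma$, is $\pi$-periodic, and satisfies $Y_k''+Y_k=2Z_k^\perp$. The form $\mathcal B$ is symmetric. Any interval of length $\pi$ may be used in these integrals.

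\begin{lemma}\label{second}
Let $k$ and $l$ be odd tensors with disjoint supports. If $k$, $l$ and $k+l$ are integrable, then $\mathcal B(k,l)=\mathcal I\kappa$ for some smooth symmetric $2$-tensor $\kappa$.
\end{lemma}

\begin{proof}
Let $g_\tau$ be a curve of Zoll metrics with first derivative $k$ and second derivative $k_2$ at $\tau=0$. Let $\gamma_\tau$ be the unit speed $g_\tau$-geodesic with the initial point and direction of $\gamma$, and let $Y$ be the variation field at $\tau=0$. Each $\gamma_\tau$ is $2\pi$-periodic, is critical for the $g_\tau$-energy, and has the same energy. Therefore $\int\partial_\tau g_\tau(\dot\gamma_\tau,\dot\gamma_\tau)\,dt=0$ for all $\tau$. Differentiating gives
$$\mathcal Ik_2(\gamma)=-\int_0^{2\pi}\langle Z_k,Y\rangle\,dt .$$

Put $f=k(\dot\gamma,\dot\gamma)$. Then $\langle Z_k,\dot\gamma\rangle=-f'$, and the unit speed condition gives $2\langle Y,\dot\gamma\rangle'=-f$. The linearized geodesic equation gives $2\big((Y^\perp)''+Y^\perp\big)=Z_k^\perp$. So $Y^\perp-\frac14Y_k$ is a combination of $\cos t$ and $\sin t$, and is orthogonal to the $\pi$-periodic field $Z_k^\perp$. Hence
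$$\mathcal Ik_2=\tfrac12\int_0^{2\pi}k(\dot\gamma,\dot\gamma)^2\,dt-\tfrac12\,\mathcal B(k,k).$$
Subtract this identity and the one for $l$ from the one for $k+l$. The first terms on the right cancel because the supports are disjoint.
\end{proof}

Choose affine coordinates $(z,y)\in\R\times\R^{n-1}$ on $H$, and describe lines by $y=p+qz$. Let $P(z)\in\{x_0=1\}$ be the point with parameter $z$ on such a line, and put $\gamma=P/|P|$. The number $w=|P\wedge P_z|$ does not depend on $z$, and $|\gamma_z|=w/|P|^2$. For $n\geq3$, John's operator is
$$J=\partial_{p_1}\partial_{q_2}-\partial_{p_2}\partial_{q_1}.$$
The next Lemma is the spherical form of a standard range condition \cite{John,Sha}.

\begin{lemma}\label{john}
Every smooth symmetric $2$-tensor $\kappa$ on $S^n$ satisfies $J^3(w\,\mathcal I\kappa)=0$.
\end{lemma}

\begin{proof}
As $\mathcal I$ annihilates odd tensors, assume that $\kappa$ is even. With $q_0=1$,
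$$w\,\mathcal I\kappa=2\int_\R|P|^2\kappa(\gamma_z,\gamma_z)\,dz=\int_\R\sum_{i,j}q_iq_j\,\kappa_{ij}(z,p+qz)\,dz$$
for smooth functions $\kappa_{ij}$. The operator $J$ annihilates every function $F(z,p+qz)$. Each commutator $[J,q_i]$ is zero or a derivative in $p$, and so commutes with $J$ and with every $q_j$. Thus $J^3$ annihilates the integrand. Since $\kappa$ descends to $\R P^n$, the integrand extends to a density on the circle $\R\cup\{\infty\}$, smooth jointly in the point of the circle and in $(p,q)$. Differentiation under the integral is therefore allowed.
\end{proof}

Now adopt the hypotheses of Proposition \ref{key}. Fix an elliptic point $x\in L=L_r$, and put $e=\nabla s(x)$. For $c\in C_c^\infty(I\setminus\{r\})$ and $v\in T_xS^n\setminus\{0\}$, define
$$\mathcal E_c(v)=\int\sgn(t)\,c(s_v(t))\,f_v(t)\,dt .$$
The integral is over the interval about $t=0$ on which $\gamma_v$ lies in $H$, and the integrand is zero off $U$. The function $\mathcal E_c$ is smooth and homogeneous of degree one.

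\begin{lemma}\label{third}
The function $F_c=f_0\,\partial_e\mathcal E_c$, restricted to $T_xL$, has vanishing third derivatives at every good vector.
\end{lemma}

\begin{proof}
Let $k=(c(s)a)^{\odd}$. For a unit vector $v\in T_xL$, the variation $\gamma_{v+\epsilon e}$ has field $e\sin t$. Since $k$ vanishes near $x$ and near $\partial H$,
\begin{equation}\label{dsY}
\partial_e\mathcal E_c(v)=\int|\sin t|\,\langle Z_k(t),e\rangle\,dt=ds\big(Y_k(0)\big).
\end{equation}

Let $v_0$ be good and let $v_1\in T_xL$ be independent of $v_0$. Choose the affine coordinates with origin at $x$, so that $\partial_z=v_0$ and $\partial_{y_2}=v_1$ at $x$, and $T_xL=\{y_1=0\}$. Take $\chi\in C_c^\infty(I)$ equal to one near $r$, with small support disjoint from $\supp c$. On each line near the $z$-axis, $s$ then has exactly one critical point in the support of $\chi(s)$. It is nondegenerate, with parameter $z_*(p,q)$ and value $\psi(p,q)$.

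Let $l_\lambda=(\chi(s)e^{i\lambda s}a)^{\odd}$. Lemmas \ref{second} and \ref{john}, applied to its real and imaginary parts, give
$$J^3\big(w\,\mathcal B(k,l_\lambda)\big)=0.$$
Now $\mathcal B(k,l_\lambda)$ is the first variation, along $Y_k$, of $\int l_\lambda(\dot\gamma,\dot\gamma)\,dt$ over the part of $\gamma$ in $H$. Therefore
$$\mathcal B(k,l_\lambda)=\int e^{i\lambda s}\big(i\lambda\,\chi(s)\,a(\dot\gamma,\dot\gamma)\,ds(Y_k)+R\big)\,dt ,$$
where $R$ is smooth, independent of $\lambda$, and supported in the support of $\chi(s)$. For comparison, $G_\lambda=\int\chi(s)e^{i\lambda s}dz$ satisfies $JG_\lambda=0$. Stationary phase with parameters \cite[Section 7.7]{Hor} gives
$$w\,\mathcal B(k,l_\lambda)=\lambda^{1/2}e^{i\lambda\psi}(b+o(1)),\qquad G_\lambda=\lambda^{-1/2}e^{i\lambda\psi}(b_0+o(1))$$
as $\lambda\to\infty$. The errors tend to zero with all derivatives in $(p,q)$, the function $b_0$ does not vanish, and
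\begin{equation}\label{ratio}
b/b_0=i\,|P|^2\,a(\gamma_z,\gamma_z)\,ds(Y_k)\qquad\text{at }z=z_*.
\end{equation}

At the critical point, $\psi_{p_j}=s_{y_j}$ and $\psi_{q_j}=z_*s_{y_j}$. So the term of order $\lambda^2$ in $e^{-i\lambda\psi}Je^{i\lambda\psi}$ vanishes, and
$$e^{-i\lambda\psi}Je^{i\lambda\psi}=i\lambda T+J,\qquad T=V+(J\psi),$$
where
$$V=s_{y_1}(\partial_{q_2}-z_*\partial_{p_2})-s_{y_2}(\partial_{q_1}-z_*\partial_{p_1}).$$
The leading terms in $\lambda$ yield $Tb_0=0$ and $T^3b=0$. The first equation gives $T(b_0\phi)=b_0V\phi$ for every function $\phi$, so the second becomes $V^3(b/b_0)=0$.

Consider the lines through $x$ with directions $v_0+\epsilon v_1$. For these, $z_*=0$ and $s_{y_2}=0$, so $V$ is the nonzero constant $s_{y_1}(x)$ times $\partial_\epsilon$. By \eqref{dsY} and \eqref{ratio}, $b/b_0$ is a nonzero constant times $F_c(v_0+\epsilon v_1)$. Thus $\partial_{v_1}^3F_c(v_0)=0$. By continuity this holds for all $v_1\in T_xL$, and the Lemma follows by polarization.
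\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Replacing $s$ by $-s$ if necessary, assume $\sigma_2>0$ on $T_xL\setminus\{0\}$. Fix a good vector $v_0$. For $v\in T_xS^n$ near $v_0$, the function $s_v$ has a nondegenerate minimum at a time $t_*(v)$ near zero, with value $\psi(v)\leq r$. On $T_xL$ we have $t_*=0$ and $\psi=r$, and hence $\partial_e\psi=0$. Define
$$E_0(v)=\left(\frac{2f_v'}{s_v''}-\frac{2f_v\,s_v'''}{3\,(s_v'')^2}\right)\Big|_{t=t_*(v)} .$$

\vskip5pt
\noindent\textbf{Claim.} On $T_xL$, the function $f_0\,\partial_eE_0$ agrees near $v_0$ with a polynomial.

\begin{proof}[Proof of Claim]
Let $c$ be supported near $r$ but away from $r$. For $v$ near $v_0$ and sufficiently close to $T_xL$, changing variables gives
$$\mathcal E_c(v)=\int c(\rho)E(\rho,v)\,d\rho,\qquad E(\rho,v)=\sum_{s_v(t)=\rho}\sgn(t)\,\frac{f_v(t)}{|s_v'(t)|}.$$
As $c$ is arbitrary, Lemma \ref{third} shows that for each $\rho\neq r$ near $r$, the function $f_0\,\partial_eE(\rho,\cdot)$ on $T_xL$ has vanishing third derivatives near $v_0$. The neighborhood of $v_0$ can be taken independent of $\rho$.

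Since $v_0$ is good, the roots $t$ away from zero are simple. They contribute a function that is smooth in $(\rho,v)$ across $\rho=r$. When $\rho<r$ there are no other roots. When $\rho>r$ there are two more, one on each side of zero.

To compute their contribution, use the Morse lemma with parameters to write
$$s_v=\psi(v)+\xi^2,\qquad f_v\,dt=\Phi(\xi,v)\,d\xi,$$
with $\xi$ increasing in $t$. The two roots contribute
$$\frac{\Phi(\sqrt\eta,v)-\Phi(-\sqrt\eta,v)}{2\sqrt\eta},\qquad\eta=\rho-\psi(v).$$
This is smooth in $(\eta,v)$ up to $\eta=0$, where it equals $\Phi_\xi(0,v)$. Taylor expansion of $s_v$ at $t_*$ gives $\Phi_\xi(0,v)=E_0(v)$. Because $\partial_e\psi=0$ on $T_xL$, the jump of $f_0\,\partial_eE$ across $\rho=r$ is $f_0\,\partial_eE_0$. The one-sided limits exist with all derivatives along $T_xL$, so this jump also has vanishing third derivatives.
\end{proof}

It remains to examine the poles of $\partial_eE_0$. Put $\mu=|e|^2>0$. Differentiating $s_v'(t_*)=0$ gives $\partial_et_*=-\mu/\sigma_2$ on $T_xL$. Hence, on $T_xL$,
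$$\partial_eE_0=\partial_e\Big(\frac{2f_1}{\sigma_2}-\frac{2f_0\sigma_3}{3\sigma_2^2}\Big)-\frac{\mu}{\sigma_2}\Big(\frac{2f_2}{\sigma_2}-\frac{8f_1\sigma_3+2f_0\sigma_4}{3\sigma_2^2}+\frac{4f_0\sigma_3^2}{3\sigma_2^3}\Big).$$
Collecting terms, there are polynomials $R_1$ and $R_2$ on $T_xL$ such that
\begin{equation}\label{poles}
f_0\,\partial_eE_0=-\frac{4\mu f_0^2\sigma_3^2}{3\sigma_2^4}+\frac{8\mu f_0f_1\sigma_3}{3\sigma_2^3}+\frac{f_0^2R_1}{\sigma_2^3}+\frac{f_0R_2}{\sigma_2^2}.
\end{equation}
By the Claim, this rational function is a polynomial.

The form $\sigma_2$ is definite in $n-1\geq2$ variables, so it is irreducible over $\R$ and therefore prime. Multiplying \eqref{poles} by $\sigma_2^4$ shows that $\sigma_2$ divides $f_0^2\sigma_3^2$. This proves (1).

Under the hypotheses of (2), the right side of \eqref{poles} becomes
$$\Big(\frac83-\frac43\Big)\frac{\mu\varphi^2\sigma_3^2}{\sigma_2^2}+\frac{R_3}{\sigma_2}$$
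for a polynomial $R_3$. As $\mu\varphi^2\neq0$, it follows that $\sigma_2$ divides $\sigma_3^2$, and hence $\sigma_3$.
\end{proof}

\end{document}
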